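# The broadcast channel has no single-letter capacity formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the capacity region of the two-receiver discrete memoryless broadcast channel cannot be written as a union, over a fixed number of auxiliary random variables at the input, of regions determined by joint entropies. No cardinality bounds are assumed, and the dependence on the entropies may be arbitrary. No such formula even approximates the sum capacity within a constant number of bits. The same holds for formulas on any fixed number of channel uses that are Lipschitz in the entropies. We also show that, for every $k$, the worst-case ratio of the $k$-letter Marton sum rate to the sum capacity is exactly $3/4$.

## 1. Introduction

A broadcast channel $T(y,z|x)$ has finite alphabets throughout. Let $C(T)$ be its sum capacity. Finding a single-letter formula for the capacity region has been open since Cover introduced the model [1].

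### Previous results

The standard inner bound is Marton's [2]. Its sum rate is

$$M(T)=\sup_{p(w,u,v,x)}\Big[\min\{I(W;Y),I(W;Z)\}+I(U;Y|W)+I(V;Z|W)-I(U;V|W)\Big].$$

Write $M_k(T)=M(T^{\otimes k})/k$, so that $M\le M_k\le C$.

In August 2026, Huang, Liu and Liu [3] showed that $M_2>M$ for some channel. Their computer-assisted proof certifies a gain of about $2.8\times10^{-6}$ nats at a fixed input distribution, and then removes the input constraint. The UV outer bound of Nair and El Gamal [4] was shown to be loose by Geng, Gohari, Nair and Yu [5], and was improved by Gohari and Nair [6]. These results refute particular formulas. They leave open whether more auxiliary variables, or even $M_2$, would give the capacity.

Körner [7] raised the general question of single-letter characterizability. Agarwal [8] proved a nonexistence theorem for channels with memory. Li [9] characterized the broadcast capacity region by a first-order formula with quantifier alternation depth 17, and asked for the simplest possible characterization. To my knowledge, no general impossibility theorem was known for the memoryless broadcast channel.

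### New results

An *$(m,k)$-test* is a pmf $p$ for $(A_1,\dots,A_m,X_1,\dots,X_k)$. The $X_i$ are channel inputs, and the auxiliaries $A_j$ have arbitrary finite alphabets. Pass the $X_i$ through independent uses of $T$. Let $h(p,T)$ be the vector of joint entropies of all nonempty subsets of the $m+3k$ variables $A_j,X_i,Y_i,Z_i$. Quantities in this section are in bits.

**Theorem 1.** Let $m,k\ge1$ and $\varepsilon,B>0$. There are a channel $T$ and a number $\Gamma\ge B$ with the following property. For every $(m,k)$-test $p$ there is a channel $T'$, on the same alphabets, such that

$$C(T')\le C(T)-\Gamma\qquad\text{and}\qquad \|h(p,T')-h(p,T)\|_\infty\le\varepsilon\Gamma .$$

If $k=1$, one can take $h(p,T')=h(p,T)$ exactly.

**Corollary 2.** Fix $m,k$, and let $F(T)=\sup_p\Phi(p,h(p,T))$, the supremum being over $(m,k)$-tests. The extended-real function $\Phi$ may also depend on the alphabets. Suppose that either

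* (a) $k=1$, with $\Phi$ arbitrary; or
* (b) there is a constant $L$ such that each $\Phi(p,\cdot)$ is $L$-Lipschitz in the sup norm or identically $-\infty$.

Then $\sup_T|F(T)-C(T)|=\infty$.

*Proof.* Suppose $|F-C|\le c$ for all channels. Apply Theorem 1 with $B>4c$ and, in case (b), with $L\varepsilon\le1/2$. For every $p$,

$$\Phi(p,h(p,T))\le F(T')+\Gamma/2\le C(T)+c-\Gamma/2 .$$

Hence $F(T)<C(T)-c$, a contradiction. ∎

In particular, there is no $m$ and no set-valued map $\mathcal R$ such that the capacity region of every broadcast channel equals

$$\overline{\operatorname{conv}}\bigcup_{p(a_1,\dots,a_m,x)}\mathcal R\big(p,h(p,T)\big).\tag{1}$$

To see this, let $\Phi$ be the supremum of the total rate over $\mathcal R$. The argument applies with or without a common message.

Since $\mathcal R$ may be empty, (1) allows arbitrary independence, Markov, cardinality and entropy constraints. Marton's region and the UV region have this form. So do the capacity regions of degraded, more capable and semideterministic channels. Case (b) covers every fixed expression built from entropies by linear combinations, minima and maxima.

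**Theorem 3.** For every $k\ge1$,

$$\inf_{T:\,C(T)>0}\frac{M_k(T)}{C(T)}=\frac34 .$$

**Scope.** These results concern formulas of the classical existential form just defined. They do not exclude formulas that also quantify universally, for example over auxiliary receivers, as in [6, 9]. They do not assert that capacity is uncomputable.

### The idea

Our construction resembles the common description scheme of Nayak, Tuncel and Gündüz [10], which builds on Tuncel [11]. There the encoder sends one description without binning it. Each receiver's channel performs a "virtual binning", which the receiver resolves using its side information. In the Gaussian case one description is optimal when the receivers' combined qualities are matched. Otherwise the worse receiver limits it.

We build a channel that literally performs the binning. Its input is an edge $(u,v)$ of a sparse bipartite graph, and the receivers see random hashes of $u$ and of $v$. The encoder holds one edge for many uses, so that earlier hashes serve as side information. It then pays the precoding cost $I(u;v)$ only once per edge.

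The edge must be replaced as soon as either receiver has learned its endpoint. The cost is therefore proportional to the larger of the two hash rates, which creates a corner in the capacity where the rates are matched. We place $K$ such corners at separated scales. The entropies of a test are affine, or nearly affine, in the $K$ mismatches. So fewer than $K$ entropies cannot certify that all the mismatches vanish.

## 2. Four lemmas

From now on $q$ is a large prime power, and **logarithms and rates are in base $q$**. The symbol $o(1)$ denotes a quantity tending to zero as $q\to\infty$ with the parameters $k,K,r,\omega$ below fixed. It is uniform over distributions, codes, block lengths and the parameter $\theta$. For example, $\log 2=o(1)$.

We use two standard facts. Marton's theorem for $T^{\otimes n}$ gives, for every $p(u,v,x^n)$,

$$nC(T)\ge I(U;Y^n)+I(V;Z^n)-I(U;V).\tag{2}$$

Fano's inequality gives

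$$C(T)\le\sup\frac1n\big[I(\mathsf M_1;Y^n)+I(\mathsf M_2;Z^n)\big],\tag{3}$$

where the supremum is over $n$, independent messages $\mathsf M_1,\mathsf M_2$, and inputs $X^n$ that are functions of the messages.

The first lemma is the usual local sparsity of a random graph.

**Lemma 4 (graphs).** Let $r\ge2$ be an integer, $0<\ell\le1$, $N=q^r$ and $D=\lceil2\log_2N\rceil+6$. For large $q$ there is a bipartite graph $E\subset\mathbb F_q^r\times\mathbb F_q^r$ such that:

* (a) every vertex has degree between $Nq^{-\ell}/2$ and $2Nq^{-\ell}$;
* (b) for every integer $1\le t\le q^\ell$ and all $f,g:\mathbb F_q^r\to[0,1]$ with $\sum f\le t$ and $\sum g\le t$,
$$\sum_{(u,v)\in E}f(u)g(v)\le Dt .$$

*Proof.* Keep each pair independently with probability $q^{-\ell}$. The expected degree is at least $q$. By Chernoff's bound and a union bound, (a) holds with probability tending to one.

By bilinearity it suffices to check (b) for indicators of $t$-element sets. A given $t\times t$ rectangle contains at least $Dt$ edges with probability at most

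$$\binom{t^2}{Dt}q^{-\ell Dt}\le(etq^{-\ell}/D)^{Dt}\le2^{-Dt}.$$

So (b) fails with probability at most $\sum_{t\ge1}N^{2t}2^{-Dt}<1/2$. ∎

Note that $\log D=o(1)$, and that both properties are symmetric in the two sides. The next lemma uses universal hashing [12].

**Lemma 5 (hashing).** Let $(u,W)$ be jointly distributed, with $u\in\mathbb F_q^r$. Let $G$ be an independent uniform $a\times r$ matrix over $\mathbb F_q$.

* (a) $H(Gu|G,W)\ge-\mathbb E\log\big(p(u|W)+q^{-a}\big)$.
* (b) If $a\ge1$, there is a function $\hat u$ of $(W,G,Gu)$ such that $G\hat u=Gu$ always, and
$$\Pr(\hat u\ne u)\le2H(Gu|G,W)+o(1).$$

*Proof.* Given $(G,W)$, the observed hash value has probability $\sum_{u'}p(u'|W)\mathbf 1[Gu'=Gu]$. For fixed $(u,W)$, the mean of this over $G$ is at most $p(u|W)+q^{-a}$. Jensen's inequality gives (a).

For (b), let $\mathcal L=\{u':p(u'|W)\ge q^{-1/2}\}$, so that $|\mathcal L|\le\sqrt q$. By (a),

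$$H(Gu|G,W)\ge\tfrac12\Pr(u\notin\mathcal L)-\log2 .$$

Choose $\hat u$ with the observed hash value, taking it from $\mathcal L$ if possible. When $u\in\mathcal L$, an error requires a collision with another member of $\mathcal L$. This has probability at most $q^{-1/2}$. ∎

The next lemma drives the converse. While $v$ remains uncertain, each unit of entropy in $u$ costs $\ell/r$ units of mutual information.

**Lemma 6 (cost of an edge).** Let $E$ be as in Lemma 4, with $\ell\le1/2$. Let $(u,v)$ be any random pair in $\mathbb F_q^r\times\mathbb F_q^r$. Let $z\in\mathbb F_q^b$ be a function of $v$, where $b\ge1$. Then

$$I(u;v)\ge\ell\left[\frac{H(u)}r-\Pr\big((u,v)\notin E\big)-2\big(b-H(z)\big)\right]-o(1).$$

*Proof.* Let $\alpha,\beta$ be the marginal pmfs, and put $\mu(u,v)=\max\{\alpha(u),\beta(v),q^{-\ell}\}$. Let $\varphi=1/\mu$ on $E$ and $\varphi=1$ off $E$. Nonnegativity of relative entropy gives

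$$I(u;v)\ge\mathbb E\log\varphi-\log\sum_{u,v}\alpha(u)\beta(v)\varphi(u,v).\tag{4}$$

Group the edges according to $1/(2t)<\mu\le1/t$, where $t=1,2,4,\dots$ and $t\le q^\ell$. Apply Lemma 4(b) with $f=t\alpha\mathbf 1[\alpha\le1/t]$ and $g=t\beta\mathbf 1[\beta\le1/t]$. Each group contributes at most $2t\cdot Dt/t^2=2D$ to the sum in (4). That sum is therefore at most $1+2D(1+\log_2q)$, and its logarithm is $o(1)$.

Let $\mathcal B$ be the event $\beta(v)>q^{-1/2}$. Pointwise,

$$\log\varphi\ge\frac\ell r\min\{-\log\alpha(u),r\}-\ell\,\mathbf 1[(u,v)\notin E]-\ell\,\mathbf 1_{\mathcal B}.$$

Indeed, if either indicator is one, the right side is nonpositive. Otherwise the left side equals $\min\{-\log\alpha(u),\ell\}$.

Since $(\alpha+q^{-r})/2$ is a pmf, Gibbs' inequality gives

$$\mathbb E\min\{-\log\alpha(u),r\}\ge-\mathbb E\log(\alpha(u)+q^{-r})\ge H(u)-\log2 .$$

On $\mathcal B$ the variable $z$ takes at most $\sqrt q$ values. Hence $H(z)\le\log2+b-\Pr(\mathcal B)/2$. Substituting these bounds into (4) proves the lemma. ∎

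**Lemma 7 (holding an edge).** Let $(u,v)$ be uniform on a graph $E$ from Lemma 4. Then $I(u;v)\le\ell+o(1)$.

Further, let $t$ be a sum of independent $\{0,1,2\}$-valued variables, with mean $\lambda\le(1-\delta)r$, where $0<\delta<1$. Given $t$, let $G$ be a uniform $t\times r$ matrix, with $(t,G)$ independent of $(u,v)$. Then

$$H(Gu|t,G)\ge\lambda-\rho-o(1),\qquad \rho=\frac2\delta e^{-\delta^3r/2},$$

and likewise for $v$.

*Proof.* Lemma 4(a) gives $|E|\ge N^2q^{-\ell}/2$ and $p(u)\le4/N$. The first inequality bounds $I(u;v)$. The second, with Lemma 5(a), gives

$$H(Gu|t,G)\ge\mathbb E\min\{t,r\}-\log5=\lambda-\mathbb E(t-r)^+-\log 5 .$$

On $[0,2]$, convexity gives $e^{\delta x/2}\le1+x(e^\delta-1)/2\le1+x(\delta+\delta^2)/2$. Therefore

$$\mathbb E(t-r)^+\le\frac2\delta\,\mathbb Ee^{\delta(t-r)/2}\le\frac2\delta\exp\Big(\frac{\lambda(\delta+\delta^2)-\delta r}2\Big)\le\rho .\qquad∎$$

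## 3. The channels

Fix integers $K\ge1$ and $r\ge8$, and a number $\omega\in(0,1]$. For $j=1,\dots,K$ put

$$\ell_j=r^{-3j},\qquad w_j=\kappa r^{3j},$$

where $\kappa$ is chosen so that $\sum_jw_j=\omega$. Thus $w_j\ell_j=\kappa$ for every $j$. Put $\gamma=\kappa/(2r)$. Let $E_j$ be a graph from Lemma 4 with parameter $\ell_j$.

For $\theta\in[-1,1]^K$ we define a channel $T_\theta$. Its input is a tuple of edges

$$x=\big((u^{(j)},v^{(j)})\big)_{j\le K}\in E_1\times\dots\times E_K .$$

At each use the channel draws a fresh state $S=(\sigma,G,\xi)$, independent of the input, with three independent parts.

* The selector $\sigma$ equals $0$ with probability $1-\omega$. It equals $(j,2)$ with probability $w_j(1+\theta_j)/2$, and $(j,1)$ with probability $w_j(1-\theta_j)/2$.
* The matrix $G$ is uniform in $\mathbb F_q^{3\times r}$.
* The bit $\xi$ has its bias chosen so that $H(S)$ does not depend on $\theta$. This is possible because $H(\sigma)$ varies by at most one bit.

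If $\sigma=(j,a)$, the use is *active*. Then $y$ consists of the first $a$ entries of $Gu^{(j)}$, and $z$ of the last $3-a$ entries of $Gv^{(j)}$. If $\sigma=0$, both $y$ and $z$ are empty. The outputs are

$$Y=(S,y),\qquad Z=(S,z).$$

Given that component $j$ is selected, the mean lengths of $y$ and $z$ are $(3+\theta_j)/2$ and $(3-\theta_j)/2$.

## 4. Achievability for matched receivers

**Proposition 8.** There is $r_0(K)$ such that, for all $r\ge r_0(K)$ and all $\omega$,

$$C(T_0)\ge3\omega-\gamma\left(3K+\tfrac14\right)-o(1).$$

*Proof.* Put $\delta=1/(100K)$, and let $\rho$ be as in Lemma 7. Choose $r_0\ge2/\delta$ so that $2\rho\le\delta r^{-3K}$ for all $r\ge r_0$. Set

$$n_j=\left\lfloor\frac{2(1-\delta)r}{3w_j}\right\rfloor,\qquad\lambda_j=\frac{3w_jn_j}2\in[(1-2\delta)r,(1-\delta)r].$$

Let $n$ be a common multiple of the $n_j$. For each $j$, divide time into blocks of length $n_j$. Throughout each block, hold component $j$ at one uniform edge of $E_j$. Choose all these edges independently. Let $U$ list their left endpoints and $V$ their right endpoints. By Lemma 7,

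$$I(U;V)\le\sum_j\frac n{n_j}\big(\ell_j+o(1)\big).$$

Given the states, hash symbols that come from different edges are independent. The number of symbols a receiver gets from one edge of component $j$ is a sum of independent $\{0,1,2\}$-valued variables with mean $\lambda_j$. Lemma 7 therefore gives

$$I(U;Y^n)=H(y^n|S^n)\ge\sum_j\frac n{n_j}\big(\lambda_j-\rho-o(1)\big),$$

and the same bound holds for $I(V;Z^n)$. By (2),

$$C(T_0)\ge3\omega-\sum_j\frac{\ell_j+2\rho}{n_j}-o(1).$$

Finally, $2\rho\le\delta\ell_j$ and $1/n_j\le3w_j/(2(1-2\delta)r)$. So the last sum is at most

$$3K\gamma\,\frac{1+\delta}{1-2\delta}\le3K\gamma(1+4\delta)\le\gamma\left(3K+\tfrac14\right).\qquad∎$$

## 5. Converse for every mismatch

**Proposition 9.** For all $\theta\in[-1,1]^K$,

$$C(T_\theta)\le3\omega-\gamma\left(3K+\|\theta\|_1-\frac{28K}r\right)+o(1).$$

*Proof.* Fix $n$, messages and an encoder as in (3), and define

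$$\Delta=3\omega n-I(\mathsf M_1;Y^n)-I(\mathsf M_2;Z^n).$$

We must bound $\Delta$ from below. Write $\mathbf S=S^n$. Let $a_i,b_i$ be the lengths of $y_i,z_i$, which are functions of $\mathbf S$.

**Step 1: consequences of the definition of $\Delta$.** The states are independent of the messages, so

$$\Delta=\Big[\mathbb E\sum_ia_i-H(y^n|\mathbf S)\Big]+\Big[\mathbb E\sum_ib_i-H(z^n|\mathbf S)\Big]+H(y^n|\mathsf M_1,\mathbf S)+H(z^n|\mathsf M_2,\mathbf S).$$

All four terms are nonnegative. Let $J$ be a set of times determined by $\mathbf S$. Bounding the entropy of the symbols outside $J$ by their number gives

$$H(y_J|\mathbf S)\ge\mathbb E\sum_{i\in J}a_i-\Delta,\qquad H(z_J|\mathbf S)\ge\mathbb E\sum_{i\in J}b_i-\Delta.\tag{5}$$

Since $I(\mathsf M_1;\mathsf M_2|\mathbf S)=0$, we also have

$$I(\mathsf M_1,y^n;\mathsf M_2,z^n|\mathbf S)\le H(y^n|\mathsf M_1,\mathbf S)+H(z^n|\mathsf M_2,\mathbf S)\le\Delta.\tag{6}$$

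**Step 2: recovering the endpoints.** At an active time $i$, let $(u_i,v_i)$ be the selected edge of $X_i$. For each active value of $\sigma_i$, apply Lemma 5(b) to $u_i$, with side information $W=(\mathsf M_1,Y^{i-1})$ and the rows of $G_i$ that produce $y_i$. This gives an estimate $\hat u_i$ that is a function of $(\mathsf M_1,y^n,\mathbf S)$. Moreover, $y_i$ is a function of $(\hat u_i,\mathbf S)$. Define $\hat v_i$ in the same way from $(\mathsf M_2,z^n,\mathbf S)$.

Future states are independent of the messages and the past, so

$$\sum_iH(y_i|\mathsf M_1,Y^{i-1},S_i)=H(y^n|\mathsf M_1,\mathbf S),$$

and similarly for $z$. Consequently

$$\mathbb E\,\#\{\text{active }i:(\hat u_i,\hat v_i)\ne(u_i,v_i)\}\le2\Delta+n\,o(1).\tag{7}$$

**Step 3: separating the components.** Let $J_j$ be the set of times at which component $j$ is selected. Define

$$U_j=(\hat u_i)_{i\in J_j},\qquad V_j=(\hat v_i)_{i\in J_j},\qquad P_j=(U_{j'},V_{j'})_{j'<j},$$

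$$c_j=I(U_j;V_j|P_j,\mathbf S),\qquad g_j=H(P_j|\mathbf S).$$

The chain rule, data processing and (6) give

$$\sum_jc_j\le I(U_1,\dots,U_K;V_1,\dots,V_K|\mathbf S)\le\Delta.\tag{8}$$

Each pair $(\hat u_i,\hat v_i)$ has entropy at most $2r$. Since the weights grow geometrically,

$$g_j\le2rn\sum_{j'<j}w_{j'}\le\frac{4nw_j}{r^2}.\tag{9}$$

**Step 4: the cost of one component.** Suppose $\theta_j\ge0$. If $\theta_j<0$, exchange the two receivers in this step.

Condition on a value of $\mathbf S$. For $i\in J_j$, let $W_i$ consist of $P_j$ and the estimates $\hat u_{i'}$ with $i'\in J_j$ and $i'<i$. Under this conditioning,

$$\sum_{i\in J_j}I(\hat u_i;\hat v_i|W_i)\le I(U_j;V_j|P_j),$$

$$\sum_{i\in J_j}H(\hat u_i|W_i)=H(U_j|P_j),\qquad\sum_{i\in J_j}H(z_i|W_i)\ge H(z_{J_j}|P_j,U_j).$$

Apply Lemma 6, with the graph $E_j$, to $(\hat u_i,\hat v_i,z_i)$ given each value of $W_i$. Sum over $i\in J_j$ and average over all the conditioning. A correctly recovered pair is an edge, so (7) bounds the non-edge terms. We obtain

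$$c_j\ge\ell_j\left[\frac{H(U_j|P_j,\mathbf S)}r-2\Delta-2\Big(\mathbb E\sum_{i\in J_j}b_i-H(z_{J_j}|P_j,U_j,\mathbf S)\Big)\right]-n\,o(1).\tag{10}$$

Given $\mathbf S$, the string $y_{J_j}$ is a function of $U_j$. By (5),

$$H(U_j|P_j,\mathbf S)\ge H(y_{J_j}|\mathbf S)-g_j\ge\frac{nw_j(3+|\theta_j|)}2-\Delta-g_j .$$

Given $\mathbf S$, the string $z_{J_j}$ is a function of $V_j$. By (5) and (8),

$$H(z_{J_j}|P_j,U_j,\mathbf S)\ge H(z_{J_j}|\mathbf S)-g_j-c_j\ge\mathbb E\sum_{i\in J_j}b_i-2\Delta-g_j .$$

Substitute these two bounds into (10), and then use (9):

$$\begin{aligned}c_j&\ge n\gamma(3+|\theta_j|)-7\ell_j\Delta-3\ell_jg_j-n\,o(1)\\&\ge n\gamma\big(3+|\theta_j|-24/r\big)-7\ell_j\Delta-n\,o(1).\end{aligned}$$

**Step 5: summing.** We have $7\sum_j\ell_j\le14/r^3\le1/r$. By (8),

$$(1+1/r)\Delta\ge n\gamma\big(3K+\|\theta\|_1-24K/r\big)-n\,o(1).$$

The expression in parentheses on the right lies in $[0,4K]$. Dividing it by $1+1/r$ therefore lowers it by at most $4K/r$. The proposition now follows from (3). ∎

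## 6. Proof of Theorem 1

Take $K=2^{m+3k}$ and fix an integer $r\ge\max\{r_0(K),112K\}$. Put

$$\Gamma=\frac\gamma3=\frac{\omega}{6r\sum_{j\le K}r^{3j}} .$$

Since $\Gamma$ is proportional to $\omega$, we can fix $\omega>0$ so small that

$$\tfrac32k^2(k-1)\omega^2\le\varepsilon\Gamma.\tag{11}$$

Propositions 8 and 9 give $C(T_0)-C(T_\theta)\ge\gamma/2-o(1)$ whenever $\|\theta\|_\infty=1$. Choose $q$ so large that

$$C(T_\theta)\le C(T_0)-\Gamma\quad\text{whenever }\|\theta\|_\infty=1,\tag{12}$$

and so that the gap in bits, $\Gamma\log_2q$, is at least $B$. Let $T=T_0$. Note that $T$ has been chosen before the test.

Now fix a test $p$. Any subset of its $m+3k$ variables has the form $\mathcal F=(\mathcal F_0,Y_I,Z_J)$, where $\mathcal F_0$ consists of auxiliaries and inputs, and $I,J\subset\{1,\dots,k\}$. The states are independent of one another and of all auxiliaries and inputs. Hence, under $T_\theta$,

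$$H(\mathcal F)=H(\mathcal F_0)+|I\cup J|\,H(S)+\sum_{s_1,\dots,s_k}\eta_{\mathcal F}(s^k)\prod_{i=1}^k\Pr\nolimits_\theta(\sigma=s_i),\tag{13}$$

where

$$\eta_{\mathcal F}(s^k)=H(y_I,z_J\mid\mathcal F_0,G^k,\sigma^k=s^k)\in[0,3k].$$

None of $H(\mathcal F_0)$, $H(S)$ and $\eta_{\mathcal F}$ depends on $\theta$.

The terms of the sum in (13) with at most one active use are affine in $\theta$. The probability of two or more active uses is at most $\binom k2\omega^2$. So the remaining terms add up to a number in $[0,\frac32k^2(k-1)\omega^2]$. It follows that

$$h(p,T_\theta)-h(p,T_0)=\Lambda_p\theta+e_p(\theta),\qquad\|e_p(\theta)\|_\infty\le\tfrac32k^2(k-1)\omega^2,$$

for a linear map $\Lambda_p$.

The entropy vector has $K-1$ coordinates, while $\theta$ has $K$. So there is $\theta$ with $\Lambda_p\theta=0$ and $\|\theta\|_\infty=1$. Take $T'=T_\theta$. Then (11) and (12) give the two required inequalities. If $k=1$, then $e_p=0$ and the entropy vectors are equal. ∎

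**Remark (auxiliaries that depend on the outputs).** For $k=1$, Corollary 2(b) also holds if a test consists of a pmf $p(x)$ and an arbitrary kernel $p(a_1,\dots,a_m|x,y,z)$. Make $\xi$ constant, which changes no capacity. For a fixed test, each $H(\mathcal F|\sigma)$ is affine in $\theta$, and

$$0\le H(\mathcal F)-H(\mathcal F|\sigma)\le\log(2K+1)=o(1).$$

The same dimension count gives a $\theta$ satisfying (12) for which the entropy vectors differ by $o(1)$. For large $q$ this is at most $\varepsilon\Gamma$.

## 7. Proof of Theorem 3

### Marton's bound always achieves three quarters

We use the UV outer bound [4]. If $(R_1,R_2)$ is achievable, there is a pmf $p(u,v,x)$ with

$$R_1\le I(U;Y),\qquad R_2\le I(V;Z),$$

$$R_1+R_2\le\min\{I(U;Y)+I(X;Z|U),\ I(V;Z)+I(X;Y|V)\}.$$

Take $R_1+R_2=C>0$ and put $\tau=R_2/C$. We mix the two superposition orders, in the spirit of randomized time division [13]. Using an independent coin, let Marton's auxiliaries $(W,U',V')$ be $((1,U),\text{const},X)$ with probability $\tau$, and $((2,V),X,\text{const})$ otherwise.

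Then $I(U';V'|W)=0$, and Marton's expression is the minimum of

$$\tau\big[I(U;Y)+I(X;Z|U)\big]+(1-\tau)I(X;Y)\ \ge\ R_1+\tau R_2$$

and

$$(1-\tau)\big[I(V;Z)+I(X;Y|V)\big]+\tau I(X;Z)\ \ge\ R_2+(1-\tau)R_1 .$$

Both right sides equal $C-R_1R_2/C\ge3C/4$. Thus $M_k\ge M\ge3C/4$.

### Three quarters is sharp

Let $r\ge4$, and let $E$ be a graph from Lemma 4 with $\ell=1$. Define a channel $T^\circ$ with input $(u,v)\in E$ and outputs

$$Y^\circ=(G,G_1u),\qquad Z^\circ=(G,G_2v),$$

where $G$ is a uniform $2\times r$ matrix with rows $G_1,G_2$. Let $T$ act as $T^\circ$ with probability $\omega\le1/k$, and give both receivers an erasure otherwise.

**Capacity.** Hold a uniform edge for $n=\lfloor r/(2\omega)\rfloor$ uses. The mean number of active uses is $n\omega\in[r/4,r/2]$. Apply Lemma 7 with $\delta=1/2$, so that $\rho\le4$. By (2),

$$C(T)\ge2\omega-9/n-o(1)\ge\omega(2-36/r)-o(1).\tag{14}$$

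**One active use.** We claim that every joint law of $(U,V,X)$ satisfies

$$I(U;Y^\circ)+I(V;Z^\circ)-I(U;V)\le1+o(1).\tag{15}$$

Let $\alpha,\beta$ be the pmfs of the endpoints $u,v$ of $X$. Given $G$, the observed value $y=G_1u$ has probability at least $\alpha(u)$. Gibbs' inequality with the reference pmf $(p(y|G)+1/q)/2$ gives

$$H(y|G)\le\log2-\mathbb E\log(\alpha(u)+1/q).$$

Combining this with Lemma 5(a), we get

$$I(U;Y^\circ)\le\log2+\mathbb E\log(1+\phi),\qquad\phi=\frac{p(u|U)}{\alpha(u)+1/q}\le q .$$

The same bound holds for $I(V;Z^\circ)$, with $\psi=p(v|V)/(\beta(v)+1/q)$ in place of $\phi$. By Jensen's inequality, the left side of (15) is at most

$$\log4+\log\mathbb E\left[(1+\phi)(1+\psi)\frac{p(U)p(V)}{p(U,V)}\right].$$

Use $(1+\phi)(1+\psi)\le1+2q+\phi\psi$, and in the $\phi\psi$ term bound $p(u,v|U,V)$ by $\mathbf 1[(u,v)\in E]$. The expectation is then at most

$$1+2q+\sum_{(u,v)\in E}\frac{\alpha(u)}{\alpha(u)+1/q}\cdot\frac{\beta(v)}{\beta(v)+1/q}\le1+2q+Dq,$$

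by Lemma 4(b) with $t=q$. This proves (15).

Now take any $(W,U,V,X)$. Apply (15) conditionally on $W$, and average the result with the inequality $I(W,U;Y^\circ)+I(W,V;Z^\circ)\le2$. Since $I(U;V|W)\ge0$, we obtain

$$\frac{I(W;Y^\circ)+I(W;Z^\circ)}2+I(U;Y^\circ|W)+I(V;Z^\circ|W)-I(U;V|W)\le\frac32+o(1).\tag{16}$$

**$k$ uses.** Fix $(W,U,V,X^k)$, and let $Y_i^\circ,Z_i^\circ$ be the outputs of $T^\circ$ on input $X_i$. Conditioning on the erasure pattern gives

$$I(U;Y^k|W)\le\omega\sum_{i=1}^kI(U;Y_i^\circ|W)+k\binom k2\omega^2 .$$

The analogous bounds hold for $I(V;Z^k|W)$, $I(W;Y^k)$ and $I(W;Z^k)$. Also $I(U;V|W)\ge k\omega I(U;V|W)$.

Bound the minimum in Marton's expression by the average, and apply (16) to each $X_i$. This yields

$$M_k(T)\le\omega\left(\tfrac32+2k^2\omega\right)+o(1).$$

Compare this with (14). Letting first $q\to\infty$, and then $\omega\to0$ and $r\to\infty$, shows that $\inf_TM_k(T)/C(T)\le3/4$. ∎
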